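\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\title{Bilinear estimates and spectral subconvexity on ${\rm GL}(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of ${\rm PGL}(3)$ of level one whose three Langlands parameters are of size $T$. We prove $L(1/2,\pi)\ll T^{\frac58+\frac1{100}+\varepsilon}$. There is no condition on the archimedean type or on the distance to the Weyl chamber walls.
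\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Let $\pi$ be a cuspidal automorphic representation of ${\rm PGL}_3$ over $\mathbb{Q}$, unramified at all finite places. Its infinitesimal character is a triple $\mu=(\mu_1,\mu_2,\mu_3)$ with sum zero; for a Maa{\ss} form this is the Langlands parameter. We put $T=\|\mu\|$ and assume
\begin{equation}\label{hyp}
|\mu_j|\geq c_0T\qquad(j=1,2,3)
\end{equation}
for a fixed $c_0>0$. The convexity bound for $L(1/2,\pi)$ is then $T^{3/4+\varepsilon}$.

Blomer and Buttcane \cite{BB1} were the first to lower this exponent. By an amplified fourth moment they obtained $\frac34-\frac1{120000}$ for Maa{\ss} forms satisfying \eqref{hyp} and $|\mu_i-\mu_j|\asymp T$, and they treated non-spherical forms in \cite{BB2}. Sharma \cite{Sh} raised the saving to about $1/4000$, and Kumar, Mallesham and Singh \cite{KMS} considered certain forms near the walls. Nelson's theorem for ${\rm GL}(n)$ \cite{Ne} needs only \eqref{hyp} and gives $\frac34-\frac1{372}+\varepsilon$. Much more is known in the $t$-aspect for a fixed form, where Aggarwal, Leung and Munshi \cite{ALM} reached the exponent $5/8$. We come within $1/100$ of this value in the spectral aspect.

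\begin{theorem}\label{thm}
Under the assumption \eqref{hyp} we have
$$L(1/2,\pi)\ll_{c_0,\varepsilon}T^{\frac{127}{200}+\varepsilon}.$$
\end{theorem}

Self-dual forms do not satisfy \eqref{hyp} and are not covered. The natural target of the method is $5/8$. We fall short of it because of a degenerate range described below.

We use neither an amplifier nor a trace formula, but we borrow several ideas. The plan of bounding a Rankin--Selberg period by $\int|\Psi|^2|\Theta|^2$ comes from Bernstein--Reznikov \cite{BR2} and Michel--Venkatesh \cite{MV}, and our argument may be viewed as a rank two relative of \cite{BJN}. Localized vectors are taken from Nelson--Venkatesh \cite{NV}. Wave packets of Eisenstein series with zeros on the walls, and the use of the Casimir operators to control a vector in the Kirillov model, appear in \cite{Ne}. The trace argument in Lemma \ref{lemRS}(b) is that of \cite{BR1}. The main new ingredient is Lemma \ref{lemB}, an automorphic counterpart of the bilinear $L^2$-estimates for transversal waves in harmonic analysis.

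\subsection{A heuristic roadmap}
This subsection is informal and is not used later. Let $U\asymp T^{3/4}$. We construct unit vectors $\varphi$, $\Psi$, $\Theta$, where $\varphi\in\pi$, $\Psi$ is a wave packet of minimal Eisenstein series with bounded parameters, and $\Theta$ is an incomplete mirabolic Eisenstein series, such that
$$|L(1/2,\pi)|^6\approx U^5|\langle\varphi,\Psi\Theta\rangle|^2\leq U^5\int|\Psi|^2|\Theta|^2 .$$
This amounts to a sixth moment over $U^5=T^{15/4}$ forms. If the last integral were bounded, we would get the exponent $5/8$.

We cut $\Psi$ into pieces whose frequencies lie near given nilpotent matrices $\xi,\xi'$. After conjugation, $\xi$, $\xi'$ and $\xi-\xi'$ have a common size $S\leq U$, and $\xi-\xi'$ has eigenvalues of size $\kappa S$, say. The part of $|\Theta|^2$ that correlates with such a pair has $L^2$-norm $\kappa^{1/2}(S/U)^4$ (Lemma \ref{lemE}). Moreover, $|\Theta|^2$ is almost invariant under a four-dimensional group, over which we may average the product of the two pieces. We show that this average has $L^2$-norm at most $\min(\kappa^{-1},S^{1/3})$ (Lemma \ref{lemB}).

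For $\kappa\asymp1$ this is exactly what is needed. For small $\kappa$ transversality degenerates and we lose up to $S^{1/6}$. Van der Corput's inequality removes the degenerate pairs with $S>U^{24/25}$ at the price of a factor $U^{2/25}$, which accounts for the extra $1/100$.

\subsection{Notation}
We fix a small $\delta>0$ and a much smaller $\varepsilon>0$, and put $c=T^{-\delta}$. We write $A\lle B$ for $|A|\ll T^{O(\varepsilon)}B$ and $A\lesssim B$ for $|A|\ll T^{O(\delta)}B$, with absolute constants in the exponents. A quantity is negligible if it is $O(T^{-A})$ for any prescribed $A$. A function is \emph{adapted} to a box if it is supported there and has bounded derivatives of each order once the box is rescaled to the unit cube.

Let $G={\rm SL}_3(\RR)={\rm PGL}_3(\RR)$ and $X={\rm SL}_3(\ZZ)\backslash G$. Group elements are tacitly scaled to determinant one, and Lie algebra elements are replaced by their traceless parts. Let $N$ be the upper unipotent group and $P\subseteq{\rm PGL}_3(\RR)$ the group of matrices with last row $(0,0,1)$. We write $g\Psi$ for right translation, and $\partial_Y$ for the derivative along $Y\in\mathfrak g$ divided by $2\pi i$. For $y\in\RR^2$ let $\bar n(y)=1+y_1E_{31}+y_2E_{32}$.

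\section{Preparing the test vectors}

\subsection{Localized vectors}
We identify $\mathfrak g^*$ with the real traceless matrices. Let $1\leq S\leq T$. To an affine function $\ell(\xi)=\tr(\xi Y)+a$ we attach the operator $\hat\ell=S^{-1}\partial_Y+a$. Given a bounded set $\cZ\subseteq\mathfrak g^*$, we call $\ell$ admissible if $|\ell|\leq1$ on the $1/S$-neighbourhood of $\cZ$. A smooth vector $v$ is \emph{localized in $\cZ$ with size $A$} (at scale $S$) if
$$\|\hat\ell_1\cdots\hat\ell_nv\|\ll_nA$$
for all $n\geq0$ and all admissible $\ell_j$. For bounded $g$, the vector $gv$ is then localized in $g\cZ g^{-1}$. Let $\cZ^+$ be the set on which all admissible functions are bounded by $T^\varepsilon$.

\begin{lemma}\label{lemsupp}
Let $v,v'$ be vectors in a unitary representation, localized in $\cZ,\cZ'$ with size $T^{O(1)}$. If $\cZ^+\cap\cZ'^+=\emptyset$, then $\langle v,v'\rangle$ is negligible.
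\end{lemma}

\textbf{Proof.} The convex set $\cZ^+$ contains the dilate by $\pm\frac13T^\varepsilon$ of the $1/S$-neighbourhood of $\cZ$ about any point of $\cZ$, and likewise for $\cZ'$. A separating hyperplane therefore gives admissible functions $\ell,\ell'$ for $\cZ,\cZ'$ whose difference is a constant $a\gg T^\varepsilon$. Now $a^n\langle v,v'\rangle=\sum_j\pm\binom nj\langle\hat\ell^jv,\hat\ell'^{\,n-j}v'\rangle$. \hfill$\square$

\subsection{The Kirillov model}
Let $B\subseteq P$ be the group of matrices
$$b=\begin{pmatrix}D/x_2&&\\x_1&x_2&\\&&1\end{pmatrix},\qquad db=D^{-2}dx_1\,dx_2\,dD .$$
Consider a generic irreducible unitary representation of $G$ in its Whittaker model for the character $e(n_{12}+n_{23})$. Restriction to $P$ is injective, its image contains all smooth equivariant functions of compact support modulo $N$, and the norm $\|\phi\|^2=\int_B|\phi|^2db$ is $G$-invariant \cite{JS,Ja,Ba}.

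Put $X_{ij}=\partial_{E_{ji}}$, so that $S^{-1}X_{ij}$ is attached to $\xi_{ij}$. Then $X_{31},X_{32}$ act by multiplication with $x_1,x_2$. Let $q_2,q_3\in\RR$ be the eigenvalues of the symmetrizations of $\frac12\sum X_{ij}X_{ji}$ and $\frac13\sum X_{ij}X_{jk}X_{ki}$.

\begin{lemma}\label{lemcas}
There are $Z_1,Z_2,\gamma_1,\gamma_2\in U(\mathfrak p)$ of degrees $2,2,4,4$, independent of the representation, such that $X_{32}Z_1-X_{31}Z_2$ is multiplication by $D$ and
$$DX_{13}=q_3X_{32}-q_2Z_2+\gamma_1,\qquad DX_{23}=q_2Z_1-q_3X_{31}+\gamma_2 .$$
The leading term of $Z_j$ is $(\xi^2)_{3j}$, and the leading terms satisfy the same identities with $q_j=\frac1j\tr\xi^j$.
\end{lemma}

\textbf{Proof.} Let all indices run over $\{1,2\}$ and put $Z_j'=\sum_iX_{3i}X_{ij}$. Moving $X_{13},X_{23}$ to the right in the two Casimir operators gives
$$\sum_kX_{3k}X_{k3}\in q_2+U(\mathfrak p),\qquad\sum_kZ_k'X_{k3}\in q_3-(X_{33}+\text{const})q_2+U(\mathfrak p).$$
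We have $(Z_j'-\frac1{2\pi i}X_{3j})X_{3k}=X_{3k}Z_j'$. Multiply the first relation by $Z_j'-\frac1{2\pi i}X_{3j}$ and the second by $X_{3j}$, and subtract. This eliminates $X_{j3}$ and leaves the other unknown with coefficient $\pm(X_{32}Z_1'-X_{31}Z_2')$. At the point $b$ this operator is $\partial_Y$ with $Y=D\,b^{-1}E_{12}b$, so it multiplies by $D$. \hfill$\square$

\subsection{Choice of vectors}\label{secvec}
For $\pi$ we have $q_2\ll T^2$ and, by \eqref{hyp}, $|q_3|\asymp|\mu_1\mu_2\mu_3|\asymp T^3$. Define $U>0$, $\Lambda$, $\sigma$ and $\vartheta_0$ by
\begin{equation}\label{param}
q_3=\Lambda U^2,\qquad q_2=\Lambda\sigma U,\qquad\Lambda=\pm U^2,\qquad\vartheta_0=U^{-2/25}.
\end{equation}
Thus $U\asymp T^{3/4}$ and $\sigma\ll U^{-1/3}$. The matrices
$$Y_1=E_{13},\qquad Y_2=E_{12}+E_{23}-\sigma E_{22},\qquad Y_3=E_{23}$$
span a Lie algebra $\mathfrak r$ with $\mathfrak p=\mathfrak r\oplus\mathfrak b$. We identify $k\in\RR^3$ with $\exp(k_1Y_1+k_2Y_2)\exp(k_3Y_3)$. The group law is
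\begin{equation}\label{law}
kk'=\Bigl(k_1+k_1'-k_3\frac{e^{\sigma k_2'}-1}{\sigma},\ k_2+k_2',\ e^{\sigma k_2'}k_3+k_3'\Bigr).
\end{equation}
Lebesgue measure is left invariant, and $\chi(k)=e(U(\sigma k_1+2k_2+k_3))$ is a character.

Fix a bump function $f_0$ on $B$ with small support and $f_0(1)=1$. Let $\phi_0(\diag(U^2,U,1)b)$ be the multiple of $f_0(b)$ with $\|\phi_0\|=U^{3/2}$. For $f$ supported in a small fixed neighbourhood of $0$ put
$$\phi[f]=\int f(k)\bar\chi(k)\,k\phi_0\,dk .$$
Write $bk=nb'$ with $n\in N$ and $b'\in B$. Then $\phi[f](\diag(U^2,U,1)b)$ is an oscillatory integral with phase $U(n_{12}+n_{23}-\sigma k_1-2k_2-k_3)$. For $\sigma=0$ this phase vanishes at $b=1$, and its mixed Hessian at the origin is $U$ times the perfect pairing $\tr((E_{21}+E_{32})[\cdot,\cdot])$ on $\mathfrak b\times\mathfrak n$. H\"ormander's theorem \cite[IX.1]{St} gives
\begin{equation}\label{norm}
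\|\phi[f]\|\ll\|f\|_2 .
\end{equation}
If $f$ is a fixed bump function of $(k_1,k_2,k_3/\vartheta_0)$, then $\|\phi[f]\|\asymp\|f\|_2$. To see this, open the square and apply stationary phase in $(b,k')$ at the non-degenerate critical point $k'=k$, $b=1+O(\sigma)$.

Now let
$$U^{2/3}\leq S\leq U,\qquad\vartheta=(S/U)^2,\qquad a_S=\diag(U/S,1,S/U).$$
We call $(k_1/\vartheta,k_2/\sqrt\vartheta,k_3/\sqrt\vartheta)$ the \emph{$S$-coordinates} of $k$. In these coordinates $a_S\phi[f]$ has the same shape as $\phi[f]$, with $U,\sigma,\phi_0$ replaced by $S$, $\sigma_S=\sigma S/U\ll S^{-1/3}$ and $a_S\phi_0$. It is supported in
\begin{equation}\label{support}
x_1\ll S,\qquad x_2\asymp S,\qquad D\asymp S^3 .
\end{equation}

\begin{lemma}\label{lemloc}
Let $1\geq\beta_1\geq\beta_2\geq\beta_3\geq S^{-1/2}$ and $\beta_2\geq S^{-1/3}$. Let $d_1,d_2\ll1$ and $|\sigma'-\sigma_S|\leq1/(\beta_3S)$. Suppose that, in $S$-coordinates, $f(k)e(S(\sigma'-\sigma_S)k_1)$ is adapted to a box with centre $(d_1,d_2,0)$ and sides $\asymp\beta_1,\beta_2,\beta_3$. Let $V$ be the volume of this box in the original coordinates. Then $a_S\phi[f]$ is localized with size $V^{1/2}$ in the set $\cZ(d_1,d_2)$ of nilpotent $\xi$ with
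\begin{equation}\label{box}
\begin{gathered}
|\xi_{31}-\sigma'|\leq\frac1{\beta_1S},\qquad|\xi_{21}+\xi_{32}-\sigma_S\xi_{22}-2|\leq\frac1{\beta_2S},\qquad|\xi_{32}-1|\leq\frac1{\beta_3S},\\
|\xi_{12}-d_1+\tfrac12d_2^2|\leq\beta_1,\qquad|\xi_{11}-d_2|\leq\beta_2,\qquad|\xi_{22}|\leq\beta_3 .
\end{gathered}
\end{equation}
This holds in every generic irreducible unitary representation, with constants depending polynomially on its $q_2,q_3$. For operators in $U(\mathfrak p)$ the constants do not depend on the representation.
\end{lemma}

Since $(\xi^2)_{31}=\xi_{32}\xi_{21}-\xi_{31}\xi_{22}$, the inequalities \eqref{box} imply
\begin{equation}\label{square}
(\xi^2)_{31}=1+O(1/(\beta_2S)).
\end{equation}

\textbf{Proof.} We use $S$-coordinates and write $\phi_0$ for $a_S\phi_0$. Let $\theta=E_{21}+E_{32}+\sigma_SE_{31}$. This functional vanishes on $\mathfrak b$, and on $\mathfrak r$ it is the differential of $\chi$ divided by $2\pi iS$. For $Y\in\mathfrak p$ let $Y''$ be the $\mathfrak b$-component of $k^{-1}Yk$. Integration by parts gives
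\begin{equation}\label{action}
\frac{\partial_Y}S\int f\bar\chi\,k\phi_0\,dk=\int\Bigl(\tr(k\theta k^{-1}Y)f+\frac{\mathcal D_Yf}S\Bigr)\bar\chi\,k\phi_0\,dk+\frac1S\int f\bar\chi\,k\partial_{Y''}\phi_0\,dk,
\end{equation}
where $\mathcal D_Y$ is a first order operator with smooth coefficients. For $Y=Y_1,Y_2$ it is a constant multiple of $\partial/\partial k_1$, $\partial/\partial k_2$, and in general it costs at most $1/\beta_3$. The operator $\partial_{Y''}$ vanishes for $Y\in\mathfrak r$, costs $O(1)$ for diagonal $Y$, and costs $O(U/S)\ll\beta_1S$ in general. The matrix $\xi=k\theta k^{-1}$ agrees with $\theta$ on $\mathfrak r$, and
\begin{equation}\label{orbit}
\xi_{22}=e^{-\sigma_Sk_2}k_3,\quad\xi_{33}=-k_2-k_3-\sigma_Sk_1,\quad\xi_{12}=k_1-\tfrac12k_2^2+O(|k_3|+|\sigma_S|).
\end{equation}
Normalize the six affine functions in \eqref{box} by their right hand sides. Each of them then maps our vector to a finite sum of vectors of the same kind, with other $f$ and $f_0$. By \eqref{norm}, all words in these six operators are bounded as required.

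Let $\ell$ be any admissible function. Its coefficients are $O(S)$, while lower order terms and commutators gain a factor $1/S$. By Lemma \ref{lemcas}, $S^{-3}D\hat\ell$ is therefore a polynomial in the $S^{-1}X_{ij}$, $j\leq2$, which up to terms with bounded coefficients is the polynomial $\mathcal P$ on $\mathfrak p^*$ that equals $D(\xi)\ell(\xi)$ for nilpotent $\xi$. On the box \eqref{box} we have $D(\xi)=1+O(S^{-1/3})$, so each of its points has a unique nilpotent lift. Thus $\mathcal P$ is bounded on the box, and so has bounded coefficients as a polynomial in the six normalized functions. Finally, multiplication by $S^3/D$ is bounded on \eqref{support}, and its commutator with $\partial_Y$, $Y\in\mathfrak p$, is $O(\|Y\|)$ times itself. The lemma follows by iteration. \hfill$\square$

\section{Eisenstein series}

\subsection{Wave packets}
For $s\in(i\RR)^3$ with sum zero let $I(s)$ be the spherical principal series, realized on $N\backslash G$. Put $\zeta_*(s)=\prod_{i<j}\zeta(1+s_i-s_j)$. We use three standard facts.
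\begin{itemize}
\item The Jacquet integral $F_s\mapsto W_s$ is a constant multiple of an isometry from $I(s)$ onto its Kirillov model \cite[Appendix A]{FLO}.
\item For $m_1m_2\neq0$, the Fourier coefficient of $\zeta_*(s)\Eis(F_s)$ at $e(m_1n_{12}+m_2n_{23})$ is
\begin{equation}\label{fourier}
\frac{A_s(m_1,m_2)}{|m_1m_2|}W_s(\diag(m_1m_2,m_2,1)g),
\end{equation}
with Hecke eigenvalues $A_s(m_1,m_2)\ll|m_1m_2|^\varepsilon$ \cite{Go}. Cusp forms have coefficients of the same shape.
\item If $\Eis(F_s)$ is symmetric in $s$, then the \emph{wave packet} $\Psi=\int\Eis(F_s)ds$ and the function $F=\int F_s\,ds$ satisfy $\|\Psi\|_{L^2(X)}\asymp\|F\|_{L^2(N\backslash G)}$. The constant term of $\Psi$ along a maximal parabolic is three times the wave packet of ${\rm SL}_2$ Eisenstein series formed from the $F_s$, for which the analogous norm relation holds \cite{MW}.
\end{itemize}
A point $Ng$ is determined by the last row $v$ of $g$ and the first column $v^*$ of $g^{-1}$. Given $S$, we put
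$$\|\Psi\|_{(n)}^2=\sum_{\mathcal D}\|{\tt w}^n\mathcal DF\|^2,\qquad{\tt w}=\Bigl(1+\frac S{|v|}+\frac S{|v^*|}\Bigr)(1+\log^2|v|+\log^2|v^*|),$$
where $\mathcal D$ runs over the words of length at most $n$ in the $S^{-1}X_{ij}$ and the Euler operators in $v$ and $v^*$. Bounded translations change these norms by bounded factors. If $\Psi$ is localized with respect to $\|\cdot\|_{(n)}$, then each ${\tt w}^n\mathcal DF$ is localized in $L^2(N\backslash G)$, because all derivatives of ${\tt w}$ are $O({\tt w})$. Hence Lemma \ref{lemsupp} also holds for the inner product of $\|\cdot\|_{(n)}$.

We call a function $\rho$ on $X$ \emph{tame} with constant $A$ if
$$\int_X|\rho(g)|\,\#\{v\in\ZZ^3\text{ primitive}:vg\in\mathcal B\}\,dg\leq A\,(T+\operatorname{diam}\mathcal B)^\varepsilon\vol\mathcal B$$
for all symmetric convex bodies $\mathcal B$, and the same holds with $g^{-\top}$ in place of $g$ in the counting function. Translation by a matrix of size $T^{O(1)}$ multiplies the constant by $T^{O(\varepsilon)}$.

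\begin{lemma}\label{lemRS}
There are absolute constants $n_0<n_1$ with the following properties.

{\rm(a)} For every wave packet $\Psi$, the function $|\Psi|^2$ is tame with constant $O(\|\Psi\|_{(n_0)}^2)$.

{\rm(b)} The function $K(x)=\sup_\Psi|\Psi(x)|^2/\|\Psi\|_{(n_1)}^2$ satisfies $\int_XK^2\lle S^6$.
\end{lemma}

\textbf{Proof.} (a) Let $\|\Psi\|_{(n_0)}=1$. By symmetry it suffices to count vectors $vg$. Let $r(\omega)$ be the radius of $\mathcal B$ in the direction $\omega\in S^2$, so that $\vol\mathcal B\asymp\int r^3d\omega$. We unfold the sum over $v$ and apply Parseval's identity, first in $(n_{13},n_{23})$ and then in $n_{12}$. This leaves the constant term in $(n_{13},n_{23})$, and the integrals of $|\Psi_{m_1,m_2}|^2$ over $\{v\in\mathcal B\}\subseteq N\backslash G$ for the Fourier coefficients with $m_2\geq1$ and $m_1\in\ZZ$. Integrals over $s$ can be pulled out by Cauchy--Schwarz, since the Euler operators control powers of $|s|$.

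For $m_1\neq0$ we insert \eqref{fourier}, write $g=bk$ with $k\in{\rm SO}(3)$ having last row $\omega$, and change variables. We obtain
$$\int_{{\rm SO}(3)}\int_B\frac{|W_s(bk)|^2}{|D|}\sum_{|m_1|m_2^2\leq r(\omega)^3|D|}|A_s(m_1,m_2)|^2\,db\,dk .$$
The sum is $O((r^3|D|)^{1+\varepsilon/10})$. This is acceptable, because the Kirillov norm is invariant and $D$ is a differential operator of order three.

Let $M(v)$ and $M^*(v^*)$ be the fibre integrals of $\sum|\mathcal DF|^2$, summed over words of a suitable bounded length. The constant term contributes $O(\int_{\mathcal B}M(v)dv)$. On the shell $|v|\asymp R$, Sobolev's inequality costs $S$ for each of the two angular variables, so that $M(v)\ll S^2R^{-3}\min(1,R/S)^3\leq1$.

Finally, for fixed $v^*$, the $\Psi_{0,m}$ are the Fourier coefficients of a wave packet on ${\rm SL}_2$ at height $y=|v^*|/|v|^2$. Fix also the direction $\omega\perp v^*$ of $v$ and put $y_0=|v^*|/r(\omega)^2$. For a Whittaker function $W$ on ${\rm SL}_2$ we have
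$$\sum_mm^{\varepsilon-1}\int_{y_0}^\infty|W(my)|^2\frac{dy}{y^2}\ll y_0^{-3/2}\int_0^\infty|W(y)|^2y^{1/2}\frac{dy}y,$$
and multiplication by $y$ is a derivative along a unit vector of $\mathfrak g$. Hence these terms contribute
$$\ll\int_{\RR^3}\int_{\omega\perp v^*}r(\omega)^3S^{1/2}|v^*|^{-3/2}M^*(v^*)\,d\omega\,dv^* .$$
We interchange the integrals. Restricting the direction of $v^*$ to the great circle $\omega^\perp$ costs a factor $S$ by Sobolev's inequality. We arrive at $\vol\mathcal B\int(S/|v^*|)^{3/2}M^*dv^*\ll\vol\mathcal B$.

(b) Let $\lambda_1\leq\lambda_2\leq\lambda_3$ be the successive minima of the lattice $x$. On a fixed ball $\Omega\subseteq G$, the map $g\mapsto xg$ has multiplicity $O((\lambda_3/\lambda_1)^2)$. By (a),
$$\int_\Omega|\Psi(xg)|^2dg\lle(\lambda_3/\lambda_1)^2\min(\lambda_1^3,\lambda_3^{-3})\|\Psi\|^2_{(n_0)}\leq(\lambda_3/\lambda_1)^{1/2}\|\Psi\|^2_{(n_0)}.$$
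We have $K=\sum|\Psi_i|^2$ for an orthonormal basis with respect to $\|\cdot\|_{(n_1)}$, and $K(xg)\asymp K(x)$ for $g\in\Omega$. Sobolev's inequality on $N\backslash G\cong\RR^2\times{\rm SO}(3)$ costs $S$ in each of the three compact variables, and a negative power of ${\tt w}$ is integrable over $\RR^2$. So $\sum\|\Psi_i\|_{(n_0)}^2\ll S^3$ if $n_1-n_0$ is large enough. Thus $K(x)\lle S^3(\lambda_3/\lambda_1)^{1/2}$, and $\lambda_3/\lambda_1$ is integrable over $X$. \hfill$\square$\\

The \emph{index} of two independent vectors in $\ZZ^3$ is the index of their span in its saturation. Let $\rho$ be tame with constant $1$. Let $\mathcal C$ be a cube centred at $0$ of volume $n\leq T^{O(1)}$, or its image under an element of $G$ of size $T^{O(1)}$. For $A\geq1$ we have
\begin{equation}\label{pairs}
\int_X|\rho(g)|\,\#\{(v,v')\text{ of index}\geq A:\ vg,v'g\in\mathcal C\}\,dg\lle n^2/A .
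\end{equation}
Indeed, we may assume that $\mathcal C$ is a cube. Such a pair spans a lattice plane of covolume $\Delta\ll n^{2/3}/A$, which has $O(n^{2/3}/\Delta)$ points in $\mathcal C$. These planes correspond to primitive dual vectors of length $\Delta$, so each dyadic range contributes $\lle\Delta^3(n^{2/3}/\Delta)^2$.

\subsection{Choice of wave packet}
Let $h_0=(\log T)^{2/3}$ and
$$\Omega(s)=e^{s_1^2+s_2^2+s_3^2}\prod_{i\neq j}\bigl(1-e^{h_0(s_i-s_j)}\bigr).$$
For a compactly supported $\phi$ in the Kirillov model let $F_s\in I(s)$ be the vector with $W_s|_P=\phi$, and put
$$\Psi[\phi]=\int\Omega(s)\zeta_*(s)\Eis(F_s)\,ds .$$
The integrand is symmetric in $s$, by the functional equation and \eqref{fourier}. The map $\phi\mapsto\Psi[\phi]$ commutes with $P$.

\begin{lemma}\label{lempack}
Let $\phi$ be supported in \eqref{support}. Suppose that in each $I(s)$ it is localized in $\cZ$ with size $A=T^{O(1)}$, with constants polynomial in $s$. Then $\Psi[\phi]$ is localized in $\cZ$ with size $T^{O(\varepsilon)}A$ with respect to $\|\cdot\|_{(n_1)}$.
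\end{lemma}

\textbf{Proof.} Without the weight ${\tt w}$ this is Plancherel's formula in $s$. The inverse of the Jacquet integral is a multiple of its adjoint. Hence the function $F$ attached to $\Psi[\phi]$ is a constant multiple of
$$\int_B\phi(b)\,\omega\Bigl(\frac{|x_2v_1-x_1v_2|}{D^{2/3}},\frac{|v_3^*|}{D^{1/3}}\Bigr)e\Bigl(\frac{Dv_2}{x_2(x_2v_1-x_1v_2)}-\frac{x_1v_1^*+x_2v_2^*}{v_3^*}\Bigr)db,$$
where $\omega(t_1,t_2)=\int\Omega(s)\zeta_*(s)t_1^{s_3-s_2-1}t_2^{s_2-s_1-1}ds$. The function $\Omega\zeta_*$ is entire. Shifting contours, we see that $\omega$ and its derivatives are $\ll_mT^\varepsilon\prod_j(t_j+1/t_j)^{-m}$ for every $m$. By \eqref{support}, $F$ is negligible and rapidly decaying unless $|v|,|v^*|\geq ST^{-\varepsilon}$.

The same bound controls $x_2v_1-x_1v_2$ and $v_3^*$ from both sides. Integration by parts in $D$ then restricts to $v_2\ll T^{O(1)}$, and in $x_1,x_2$ to $v^*\ll T^{O(1)}$. As $vv^*=0$, also $v\ll T^{O(1)}$. In the remaining range ${\tt w}\lle1$. By Lemma \ref{lemcas}, all derivatives of $F$ are finite sums of functions of the same form. \hfill$\square$

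\section{Two key lemmas}

We state here the two estimates on which the proof rests. They are proved in Sections \ref{secE} and \ref{secB}.

Write vectors as $v=v_3(y_1,y_2,1)$. Let $0<Q\leq T^\delta U$. By a \emph{pair sum} we mean a function
$$\cE(g)=\frac{U^2}{Q^3}\sum_{v,v'\text{ primitive}}\mathcal K(vg,v'g),\qquad\mathcal K(v,v')=e(\Lambda(y_1-y_1'))\,{\tt a}\Bigl(\frac{v_3}Q,\frac{v_3'}Q,Uy,Uy'\Bigr),$$
where ${\tt a}$ is supported in a fixed compact subset of $\RR_{>0}^2\times\RR^4$ and has $j$-th derivatives $O_j(T^{j\varepsilon})$. Let
$$J=\{\diag(1,e^h,1)\,n:\ h\in\RR,\ n\in N\}.$$
This group contains $\exp\mathfrak r$. A bounded $u\in J$ maps $y_1$ to $y_1(1+O(|y|))$, which changes $\Lambda y_1$ by $O(1)$. So $u\cE$ is again a pair sum, and its amplitude depends smoothly on $u$.

\begin{lemma}\label{lemE}
Let $U^{-1}\leq\tau,\vartheta\leq1$. Suppose that every word in
$$\frac{\partial_{E_{11}}}{\tau U},\qquad\frac{\partial_{E_{21}}}{\vartheta U},\qquad\frac{\partial_{E_{32}}}{\vartheta U},\qquad\frac{\partial_{E_{31}}}{\vartheta^{3/2}U}$$
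maps $\rho$ to a tame function with constant $\lle1$. Then every pair sum satisfies
$$\int_X\rho\,\cE\lesssim1+\min\bigl(U\tau\vartheta,\ \tau^{1/2}\vartheta^{7/4}\|\rho\|_2\bigr).$$
\end{lemma}

For the second lemma let $U^{2/3}\leq S\leq U$ and
\begin{equation}\label{kappa}
\kappa_0=c^{-2}S^{-1/3}\leq\kappa\leq1,\qquad w=c^{-1}\max\Bigl(\frac1{S^{1/2}},\frac1{\kappa^2S}\Bigr),\qquad(\beta_1,\beta_2,\beta_3)=(c,c\kappa,w).
\end{equation}

\begin{lemma}\label{lemB}
Let $|d_1|+|d_2|\asymp1$. Assume $|d_2|\asymp\kappa$, or else $d_2\ll\kappa=\kappa_0$. Let $\Psi,\Psi'$ be wave packets localized, with size $\lle1$ with respect to $\|\cdot\|_{(n_1)}$, in the sets $\cZ(0,0)$ and $\cZ(d_1,d_2)$ of Lemma \ref{lemloc}, formed with the same $\sigma'$. Then
$$\int_{u\in J,\ u=1+O(c)}|\langle u(\Psi\overline{\Psi'}),\Psi\overline{\Psi'}\rangle|\,du\lesssim\kappa^{-2}.$$
\end{lemma}

\textbf{Remark.} With $\kappa^{-1}$ in place of $\kappa^{-2}$, we could take $\vartheta_0=1$ and would obtain the exponent $5/8$. We are unable to prove this.

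\section{The mean square}

Let $f\geq0$ be a fixed bump function of $(k_1,k_2,k_3/\vartheta_0)$ with sufficiently small support, and put $\phi=\phi[f]$. Then $\|\phi\|^2\asymp\vartheta_0$.

\begin{lemma}\label{lemmain}
Let $\cE$ be a non-negative pair sum. Then $\int_X|\Psi[\phi]|^2\cE\lesssim1$.
\end{lemma}

\textbf{Proof.} Let $\Psi_k=\bar\chi(k)k\Psi[\phi_0]$. We write $\phi$ as an average of $\vartheta_0^{-1}\phi[f(k)f_1((k_1-x)/\vartheta_0)]$ over $x\ll1$, for a bump function $f_1$, and apply Cauchy--Schwarz in $x$. It then suffices to show
\begin{equation}\label{vdc}
\iint f(k)f(k')f_2\Bigl(\frac{k_1-k_1'}{\vartheta_0}\Bigr)\int_X\Psi_k\overline{\Psi_{k'}}\,\cE\ dk\,dk'\lesssim\vartheta_0
\end{equation}
for a bump function $f_2$. The inner integral and all its variants below are $O(T^{O(1)})$, by Lemmas \ref{lemRS} and \ref{lempack} and \eqref{pairs}.

\emph{Step 1: Dissection.} Put $d=k^{-1}k'$. By \eqref{law} we have $d_1\ll\vartheta_0$. We insert a smooth dyadic partition according to $|d_1|+d_2^2\asymp\vartheta$, with $U^{-2/3}\leq\vartheta\leq1$. The last piece, which we call the core, covers all of $|d_1|+d_2^2\ll U^{-2/3}$. Let $S=U\sqrt\vartheta$ and pass to $S$-coordinates. Outside the core we partition further according to $|d_2|\asymp\kappa$, the last piece being $d_2\ll\kappa_0$. On the core we put $\kappa=1$. Finally we cut the $(d_1,d_2)$-plane into boxes of size $c\times c\kappa$. There are $\lesssim1$ boxes altogether, and for each of them
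\begin{equation}\label{either}
\kappa\asymp1\qquad\text{or}\qquad\vartheta\ll\vartheta_0 .
\end{equation}

Fix a box, and let $(d_1,d_2)$ now be its centre. Let $f_3$ be adapted to the box at the origin with sides \eqref{kappa}, and let $V$ be the volume of that box in the original coordinates. We normalize so that $V^{-1}\int f_3(k_0^{-1}k)dk_0=1$, insert this identity, and replace $k,k'$ by $k_0k,k_0k'$. The variable $k_0$ ranges over a set of measure $O(\vartheta_0)$, and $\cE$ is replaced by the pair sum $k_0^{-1}\cE$. So we must bound the remaining integral by $\lesssim V$.

\emph{Step 2: The variable $k_3'$.} We have $k_3\ll w$. Consider the part $|k_3'|\geq Cw$ for a large constant $C$. By \eqref{action} and \eqref{orbit}, the operator $S^{-1}\partial_{E_{22}}$ multiplies the weight of $\Psi_k\overline{\Psi_{k'}}$ by
$$e^{-\sigma_Sk_2}k_3-e^{-\sigma_Sk_2'}k_3',$$
which has size $|k_3'|$. The coefficients of $\mathcal D_{E_{22}}$ are at most linear in $k_3'$, so the other terms have size $O((1+|k_3'|)/(wS))=O(c^2|k_3'|)$. On the pair sum the same operator costs $T^\varepsilon/S$. Repeated integration by parts on $X$ shows that this part is negligible.

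In the remaining part we separate variables by Fourier inversion. By \eqref{law}, the argument of $f_2$ is $(k_1-k_1')\vartheta/\vartheta_0$ plus a function of $k_2,k_2'$ with bounded derivatives. It produces a factor $e(\lambda(k_1-k_1'))$ with $\lambda\lesssim\vartheta_0^{-1}$, and hence $|\lambda|\leq1/w$, up to a negligible error. By Lemmas \ref{lemloc} and \ref{lempack}, it remains to prove
\begin{equation}\label{piece}
\int_Xa_S^{-1}(\Psi\overline{\Psi'})\,\cE\lesssim1
\end{equation}
for every pair sum $\cE$. Here $\Psi,\Psi'$ are localized with size $\lle1$ in $\cZ(0,0)$ and $\cZ(d_1,d_2)$, with the same $\sigma'$.

\emph{Step 3: Averaging.} We translate the integrand of \eqref{piece} by $a_S^{-1}ua_S$ and average over $u\in J$ with $u=1+O(c)$. These are bounded elements of $J$. Expanding the amplitude of the translated pair sum in a Fourier series in $u$, we may replace $a_S^{-1}(\Psi\overline{\Psi'})$ by
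$$\rho=c^{-4}\int_{u=1+O(c)}\nu(u)\,a_S^{-1}u(\Psi\overline{\Psi'})\,du,\qquad|\nu|\leq1 .$$
The entries of the matrices in $\cZ(0,0)-\cZ(d_1,d_2)$ are $O(\kappa)$ on and below the diagonal and $O(1)$ above it. Conjugation by $u$ preserves this. By Leibniz' rule and Lemma \ref{lemRS}(a), $\rho$ satisfies the hypothesis of Lemma \ref{lemE} with $\tau=\kappa\sqrt\vartheta$.

On the core $U\tau\vartheta=1$, and \eqref{piece} follows. Otherwise Lemma \ref{lemB} gives $\|\rho\|_2^2\lesssim\kappa^{-2}$. By \eqref{either},
$$\tau\vartheta^{7/2}\|\rho\|_2^2\lesssim\vartheta^4\kappa^{-1}\ll1+\vartheta_0^4(U\vartheta_0^{1/2})^{1/3}=2 .$$
This proves \eqref{piece}, and with it \eqref{vdc}. \hfill$\square$

\section{Proof of Theorem \ref{thm}}

\subsection{A smoothed sum}
Put
$$\Sigma(x)=\int_\RR L(\tfrac12+it,\pi)e^{-t^2+itx}dt,\qquad\Sigma^*=\sup_x|\Sigma(x)| .$$
By \eqref{hyp} and Stirling's formula, the factor in the functional equation at $\frac12+it$ is $\eta e^{-2ix_ct}(1+O(t^2/T))$ for $|t|\leq\log T$, where $|\eta|=1$ and $e^{x_c}\asymp T^{3/2}$. With the convexity bound this gives $|\Sigma(2x_c-x)|=|\Sigma(x)|+O(1)$. Contour shifts give $\Sigma(x)\ll\min(e^x,e^{2x_c-x})$. By Fourier inversion,
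\begin{equation}\label{Lsup}
L(\tfrac12+it,\pi)e^{-t^2}\ll(1+\Sigma^*)\log T .
\end{equation}
We may therefore assume $\Sigma^*\geq T^{1/2}$.

Choose $x\in[0,x_c]$ maximizing $|\Sigma(x)|\exp(2(x-x_c)^2/h_0^2)$. The weight is $T^{o(1)}$, so $|\Sigma(x)|\geq\Sigma^*T^{-o(1)}$. Up to a factor $1+o(1)$, this point is also a maximum on $[-2h_0,x_c+2h_0]$. Write $\prod_{i\neq j}(1-z_i/z_j)=\sum_nc_nz^n$. Only $n$ with $\sum n_j=0$ and $|n_j|\leq2$ occur, the constant term is $6$, and the other $|c_n|$ add up to at most $58$. For $n\neq0$, maximality gives $\prod_j|\Sigma(x+n_jh_0)|\leq(e^{-4}+o(1))|\Sigma(x)|^3$. Hence
\begin{equation}\label{lower}
\mathcal M:=\sum_nc_n\prod_{j=1}^3\Sigma(x+n_jh_0)\qquad\text{satisfies}\qquad|\mathcal M|\geq(\Sigma^*)^3T^{-o(1)} .
\end{equation}

\subsection{The period}
Let $Q=e^x/U\ll U$. Fix a bump function $f_4\geq0$ on $\RR^2$ of integral one. Put $\Theta(g)=\sum_{v\text{ primitive}}\Phi(vg)$, where $\Phi$ is supported on $v_3>0$ and
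$$\Phi(v)=\frac U{Q^{3/2}}e(\Lambda y_1)f_4(T^\varepsilon Uy)\int_{(1)}\zeta(3z)e^{3(z-1/2)^2}\Bigl(\frac{v_3}Q\Bigr)^{-3z}\frac{dz}{2\pi i}.$$
Split $\Phi$ smoothly into the ranges $v_3\asymp2^jQ$. If $2^jQ\leq T^\delta U$, the squared modulus of the corresponding part of $\Theta$ is $O(2^{-|j|/2})$ times a pair sum. Larger $j$ are negligible, by the rapid decay of the $z$-integral and the proof of \eqref{pairs}. So Lemma \ref{lemmain} gives $\|\Psi[\phi]\Theta\|_2\lesssim1$.

Let $\varphi\in\pi$ be the cusp form of level one whose Whittaker function $W$ restricts to $\phi$. By Rankin--Selberg theory \cite{JS} and \cite{Li},
$$\|\varphi\|^2\asymp\|\phi\|^2\operatorname*{res}_{z=1}L(z,\pi\times\tilde\pi)\lle\|\phi\|^2 .$$
Therefore
\begin{equation}\label{upper}
\mathcal I:=\langle\varphi,\Psi[\phi]\Theta\rangle\lesssim\|\phi\| .
\end{equation}
We unfold, insert \eqref{fourier}, and use
$$\zeta(3z)\sum_{m_1,m_2\geq1}\frac{A_\pi(m_1,m_2)\overline{A_s(m_1,m_2)}}{(m_1m_2^2)^z}=\prod_jL(z-s_j,\pi).$$
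Up to a non-zero absolute constant, $\mathcal I$ equals
$$\frac U{Q^{3/2}}\int\Omega(s)\int_{(1)}e^{3(z-1/2)^2}Q^{3z}\prod_jL(z-s_j,\pi)\,Z(z,s)\,dz\,ds,$$
where
$$Z(z,s)=\int_{\RR^2}f_4(T^\varepsilon Uy)e(-\Lambda y_1)\int_BW(b\bar n(y))\overline{W_s(b\bar n(y))}|D|^{z-1}db\,dy .$$

We apply Lemma \ref{lemloc} with $S=U$ and $(\beta_1,\beta_2,\beta_3)=(1,1,\vartheta_0)$. By Lemma \ref{lemcas} and \eqref{param}, we have in $\pi$
\begin{align*}
D(X_{13}-\Lambda)&=\Lambda\bigl(X_{32}(U^2-Z_1)+(X_{31}-\sigma U)Z_2\bigr)+\gamma_1,\\
DX_{23}&=\Lambda\bigl(\sigma U(Z_1-U^2)-U^2(X_{31}-\sigma U)\bigr)+\gamma_2 .
\end{align*}
By \eqref{box} and \eqref{square}, both right hand sides map $\phi$ to a vector of norm $O(U^4\|\phi\|)$. Dividing by $D\asymp U^3$, we conclude
$$\|\bar n(y)W-e(\Lambda y_1)W\|\ll U|y|\|\phi\|\ll T^{-\varepsilon}\|\phi\| .$$
Next we replace $\bar n(y)W_s$ by its Taylor polynomial $\phi_{y,s}$ in $y$ of high degree. On $\Re z=1$ the error is negligible, by Lemma \ref{lemloc} and Cauchy--Schwarz. On $P$, the support of $\phi_{y,s}$ lies in that of $\phi$, so we can now move to $\Re z=1/2$. There
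$$\|(D/U^3)^{\bar z-1}\phi_{y,s}-\phi\|\ll T^{-\varepsilon}(1+|z|+|s|)^{O(1)}\|\phi\| .$$
Hence $Z(z,s)$ may be replaced by $T^{-2\varepsilon}U^{3z-5}\|\phi\|^2$, with relative error $O(T^{-\varepsilon}(1+|z|+|s|)^{O(1)})$. We substitute $z-s_j=\frac12+it_j$. The error is estimated by \eqref{Lsup} for $|t_j|\leq\log T$ and by convexity otherwise. This gives
$$|\mathcal I|\asymp T^{-2\varepsilon}U^{-5/2}\|\phi\|^2\,\bigl|\mathcal M+O\bigl(T^{-\varepsilon/2}(\Sigma^*)^3\bigr)\bigr| .$$
Combining this with \eqref{lower} and \eqref{upper}, we obtain
$$(\Sigma^*)^3\lesssim U^{5/2}\vartheta_0^{-1/2}=U^{127/50}\asymp T^{381/200}.$$
Since $\delta$ is arbitrarily small, Theorem \ref{thm} follows from \eqref{Lsup}. \hfill$\square$

\section{Proof of Lemma \ref{lemE}}\label{secE}

\subsection{Dissection}
The elements $E_{21}$ and $E_{11}$ act on $y$ by the vector fields $y_2\,\partial/\partial y_1$ and $y_1\,\partial/\partial y_1$. They cost $T^\varepsilon$ on the amplitude, while the phase has derivatives $\Lambda(y_2-y_2')$ and $\Lambda(y_1-y_1')$. Integrating by parts against $\rho$, we may insert smooth cut-offs to
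$$y_2-y_2'\ll\vartheta_*/U,\qquad y_1-y_1'\ll\min(1,T^\delta\tau)/U,\qquad\text{where }\vartheta_*=\min(1,T^\delta\vartheta).$$
Errors here and in the next step are negligible by tameness and \eqref{pairs}.

By Taylor's formula we may replace $\rho$ by an average of $\bar n(y)\rho$ over $|y_1|\leq c/(\vartheta^{3/2}U)$, $|y_2|\leq c/(\vartheta U)$, against a bump function with many vanishing moments. We move this average to $\cE$. It translates $y$ and $y'$ simultaneously and fixes the phase. The new amplitude is $\lesssim\vartheta^{5/2}$ and is supported in $y_1\ll1/(\vartheta^{3/2}U)$, $y_2\ll1/(\vartheta U)$.

We split smoothly according to $\pm(y_1-y_1')\asymp t/U^2$, for dyadic $T^\delta\leq t\lesssim\tau U$. The lowest range also contains all smaller differences. For fixed $t$ and sign, we cut the $y$-plane into boxes of size $t/U^2\times\vartheta_*/U$. Put
$$n=Q^3t\vartheta_*/U^3\lesssim\vartheta t,\qquad M=U/(t\vartheta^{7/2}).$$
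We obtain $\lesssim M$ pieces $\cE_j$, each with a coefficient $\lesssim1/(nM)$. After a common diagonal translation, the boxes become unit squares, and $\cE_j$ is the sum over primitive pairs of a kernel
$$e(\pm t(y_1-y_1'))\,{\tt a}_j(v_3n^{-1/3},v_3'n^{-1/3},y-y^{(j)},y'-y^{(j)}).$$
Here the centres $y^{(j)}$ are $1$-separated and ${\tt a}_j$ is as in the definition of a pair sum. Except in the lowest range, $|y_1-y_1'|\asymp1$ with a fixed sign.

By tameness and \eqref{pairs} we have $\int|\rho\,\cE_j|\lle n+n^2$. So each $t$ contributes $\lesssim1+n$. This proves the bound $1+U\tau\vartheta$ and disposes of the lowest range. In the other ranges $v$ and $v'$ are independent, and by \eqref{pairs} the pairs of index greater than $n$ contribute $\lesssim1$. We remove them from $\cE_j$ and may assume $n\geq1$. It now suffices to show
\begin{equation}\label{energy}
\Bigl\|\sum_j\cE_j\Bigr\|_2^2\lesssim Mn^2,
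\end{equation}
since $(nM)^{-2}Mn^2=M^{-1}\lesssim\tau\vartheta^{7/2}$.

Translate a given piece so that $y^{(j)}=0$. Its vectors then lie in a cube of volume $O(n)$. A pair of index $a$ spans a plane of covolume $\asymp n^{2/3}/a$, which has $O(a)$ points in the cube. If the cube contains three independent lattice vectors, it contains $O(n)$ lattice points. So $\cE_j(g)$ always has $O(n^2)$ terms.

\subsection{Orthogonality}
Consider two pieces with centres $0$ and $p$, where $|p|$ exceeds a large constant. Call their variables $y,y'$ and $z,z'$. Put $\ell(y)=y_1/p_1$ if $|p_1|\geq c_1|p|$, and $\ell(y)=y_2/p_2$ otherwise, where $c_1$ is a small constant. The vector field $(\ell(y)-1)y$ comes from an element of $\mathfrak g$. On both supports it is bounded with bounded derivatives, and so is its effect on $\log v_3$. The derivative of $(y_1-y_1')-(z_1-z_1')$ along it is
$$-(y_1-y_1')-p_1\ell(z-z')+O(1/|p|),$$
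which has size $\asymp1$ in both cases. As $t\geq T^\delta$, integration by parts shows that the inner product of the two pieces is negligible. So \eqref{energy} follows from $\|\cE_j\|_2^2\lesssim n^2$.

\subsection{Counting parallelograms}
We open the square and integrate by parts along $E_{21}$ and $E_{11}$. Up to a negligible error, $\|\cE_j\|_2^2$ is bounded by the mean number of quadruples of primitive lattice vectors ${\tt v}_i=n^{1/3}l_i({\tt y}_i,1)$, $1\leq i\leq4$, such that $({\tt v}_1,{\tt v}_2)$ has index at most $n$ and
\begin{equation}\label{para}
l_i\asymp1,\quad{\tt y}_i\ll1,\quad|{\tt y}_1-{\tt y}_2|\asymp1,\quad{\tt y}_1-{\tt y}_2-{\tt y}_3+{\tt y}_4\ll\eta:=T^\delta/t .
\end{equation}
Note that $\eta n\lesssim1$. We unfold as in the mean value formulae of Siegel and Rogers \cite{Ro}.

Suppose first that the four vectors are coplanar. The mean number of pairs $({\tt v}_1,{\tt v}_2)$ of index $a$ is $O(n^2a^{-3}\sum_{e\mid a}e)$. There are $O(a)$ choices for ${\tt v}_3$. The points ${\tt y}$ of distinct primitive vectors in the plane are $\gg1/a$ apart, so there are $O(1+a\eta)\lesssim1$ choices for ${\tt v}_4$. Summing over $a\leq n$ gives $\lesssim n^2$.

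Otherwise we may assume that $d=|\det({\tt v}_1,{\tt v}_2,{\tt v}_3)|$ satisfies $1\leq d\ll n$. Integral triples with a given $d$ form $O(d^{2+\varepsilon})$ orbits under ${\rm SL}_3(\ZZ)$. Fix one, and write ${\tt v}_4=\sum_{i\leq3}r_i{\tt v}_i$. The vector $r$ lies in a lattice containing $\ZZ^3$ with index $d$. Write ${\tt y}_3-{\tt y}_1=s({\tt y}_2-{\tt y}_1)+{\tt y}^\perp$ with ${\tt y}^\perp\perp{\tt y}_2-{\tt y}_1$, so that $s\ll1$ and $|{\tt y}^\perp|\asymp d/n$. On the triples of determinant $\pm d$, the Haar measure of $G$ is
$$\asymp(n/d)^2\,dl_1\,dl_2\,dl_3\,d{\tt y}_1\,d{\tt y}_2\,ds .$$
The numbers $b_i=r_il_i/l_4$ are the barycentric coordinates of ${\tt y}_4$, and \eqref{para} gives
$$b_3-1\ll\eta n/d,\qquad b_2-1+s(b_3-1)\ll\eta .$$
Let $C$ be a large constant. If $d\leq C\eta n$, then $d\lesssim1$ and $r\lesssim1$, so these terms contribute $\lesssim n^2$. If $d>C\eta n$, then $b$ is close to $(-1,1,1)$. Hence $|r_i|\asymp1$, which leaves $O(d)$ choices for $r$. Given $r$ and $s$, the triple $l_i=b_il_4/r_i$ lies in a set of measure $O(\eta^2n/d)$. The total is
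$$\ll\sum_{d\ll n}d^{2+\varepsilon}\cdot d\cdot\frac{n^2}{d^2}\cdot\frac{\eta^2n}d\lesssim n^4\eta^2\lesssim n^2 .$$
This proves \eqref{energy} and the lemma. \hfill$\square$

\section{Proof of Lemma \ref{lemB}}\label{secB}

In this section $O$-terms may contain a factor $T^{O(\varepsilon)}$. Put $\sigma_1=1/(cS)$ and $\sigma_2=1/(c\kappa S)$. From \eqref{kappa} we get
$$|\sigma'|\ll c\kappa,\qquad w\leq c\kappa,\qquad\sigma_1\leq\sigma_2\leq\frac1{wS}\leq\min(c\kappa^2,w),\qquad|\sigma_S|w\ll\frac1{wS}.$$
Let $\cZ=\cZ(0,0)$ and $\cZ'=\cZ(d_1,d_2)$. We combine \eqref{box} and \eqref{square} with the equations $\tr\xi^2=\det\xi=0$ on $\cZ'$. It follows that every $\xi'\in\cZ'^+$ satisfies
\begin{equation}\label{entries}
\begin{gathered}
\xi'_{31}=\sigma'+O(\sigma_1),\qquad(\xi'^2)_{31}=1+O(\sigma_2),\qquad\xi'_{21},\xi'_{32}=1+O(1/(wS)),\\
\xi'_{22}=O(w),\qquad\xi'_{11}=d_2+O(c\kappa),\qquad\xi'_{13}=-2d_1d_2+O(c\kappa),\\
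\xi'_{12}-\xi'_{23}=2d_1+O(c),\qquad\xi'_{12}+\xi'_{23}=-d_2^2+O(c\kappa^2).
\end{gathered}
\end{equation}
The same holds for $\xi\in\cZ^+$ with $d_1=d_2=0$. By assumption, $|d_1|\asymp1$ or $|d_2|\asymp\kappa\asymp1$.

\subsection{Restricting the range}
Write $u=\diag(1,e^h,1)n$ with $n_{12}=r'+r$ and $n_{23}=r'-r$. We claim that the inner product in the lemma is negligible unless
\begin{equation}\label{sector}
r'\lle c\kappa,\qquad h\lle H:=c\kappa^2+|r|w .
\end{equation}
This is trivial if $\kappa\asymp1$, so let $|d_1|\asymp1$. By Lemma \ref{lemRS}(b) and Leibniz' rule, $\Psi\overline{\Psi'}\in L^2(X)$ is localized in $\cZ-\cZ'$ with size $T^{O(1)}$. By Lemma \ref{lemsupp} we may assume that there is a matrix $\Delta$ such that both $\Delta$ and $\Delta'=u\Delta u^{-1}$ satisfy the linear estimates that \eqref{entries} gives for $\xi'-\xi$. We compute
\begin{align*}
\Delta'_{13}&=\Delta_{13}-(2d_1+O(c))r'+O(c\kappa),\\
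\Delta'_{12}+\Delta'_{23}&=\Delta_{12}+\Delta_{23}-(2d_1+O(c))h+3r\Delta_{22}+O(\kappa|r'|+c\kappa^2),
\end{align*}
and \eqref{sector} follows.

\subsection{Bessel's inequality}
Regrouping the four factors, we have
$$2|\langle u(\Psi\overline{\Psi'}),\Psi\overline{\Psi'}\rangle|\leq\|\Psi\cdot u\Psi'\|_2^2+\|\Psi\cdot u^{-1}\Psi'\|_2^2 .$$
The left hand side is invariant under $u\mapsto u^{-1}$. Cover the range of $r$ by $\lesssim1$ intervals, each of length at most $c(|r|+\kappa)$ for all its points $r$. It suffices to bound
$$\mathcal J=\int_{\mathcal U}\|\Psi\cdot u\Psi'\|_2^2\,du\asymp c^{-8}\int_X\int_{\|g-1\|\leq c}\int_{\mathcal U}|\Psi(xg)\Psi'(xgu)|^2\,du\,dg\,dx,$$
where $\mathcal U$ is the set of $u=1+O(c)$ that satisfy \eqref{sector} and have $r$ in one such interval.

Equip the tensor square of the space of wave packets with the inner product induced by $\|\cdot\|_{(n_1)}$. Evaluation at $(x,x)$ has norm $K(x)$. For a linear form $\Xi$ and a family of vectors $v_\omega$, duality and Schur's test give
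$$\int|\Xi(v_\omega)|^2d\omega\leq\|\Xi\|^2\sup_\omega\int|\langle v_\omega,v_{\omega'}\rangle|\,d\omega' .$$
We apply this to the vectors $g\Psi\otimes gu\Psi'$. By Lemmas \ref{lemsupp} and \ref{lemRS}(b), $\mathcal J\lesssim1+S^6\sup_u\vol\mathcal A(u)$. Here $\mathcal A(u)$ is the set of $(g,\tilde u)\in G\times\mathcal U$ with $g=1+O(c)$ for which there are $\xi,\tilde\xi\in\cZ^+$ and $\xi',\tilde\xi'\in\cZ'^+$ with
\begin{equation}\label{incid}
g^{-1}\xi g=\tilde\xi,\qquad g^{-1}\zeta g=\tilde\zeta,\qquad\text{where }\zeta=u\xi'u^{-1},\quad\tilde\zeta=\tilde u\tilde\xi'\tilde u^{-1}.
\end{equation}
(We enlarge $\cZ^+$ and $\cZ'^+$ by a constant factor if necessary.) It remains to prove
\begin{equation}\label{volume}
\vol\mathcal A(u)\lesssim\kappa^{-2}S^{-6}.
\end{equation}

\subsection{Four equations}
Write $g=\bar n\diag(e^p,1,e^{-p})u_0$ with $u_0\in J$ and $\bar n$ lower unipotent, where
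$$\bar n_{32}=a,\qquad\bar n_{21}=b,\qquad\bar n_{31}=z+ab/2 .$$
Put $\alpha=|a|+|b|$. For a bounded matrix $M$ let $M^*=\bar n^{-1}M\bar n$. Then $(g^{-1}Mg)_{31}=e^{2p}M^*_{31}$ and
\begin{equation}\label{M31}
\begin{split}
M_{31}^*=M_{31}&+bM_{32}-aM_{21}+z(M_{33}-M_{11})\\
&+\tfrac12ab(M_{11}+M_{33}-2M_{22})+O(\alpha|z|+\alpha^3+z^2).
\end{split}
\end{equation}
Conjugation by $J$ preserves the $(3,1)$-entry. So the first two estimates in \eqref{entries} hold for $\zeta$ as well. From \eqref{entries} and \eqref{sector} we also find
\begin{equation}\label{zeta}
\begin{gathered}
\zeta_{21},\zeta_{32}=1-\sigma'r+O(H),\qquad\zeta_{12}-\zeta_{23}=2d_1+O(c),\\
(\zeta_{11},\zeta_{22},\zeta_{33})=(r+d_2,\,-2r,\,r-d_2)+O(c\kappa),
\end{gathered}
\end{equation}
and consequently
$$(\zeta^2)_{32}=-r-d_2+O(c\kappa),\quad(\zeta^2)_{21}=-r+d_2+O(c\kappa),\quad(\zeta^2)_{33}-(\zeta^2)_{11}=-2d_1+O(c).$$
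The same formulae hold for $\tilde\zeta$ with $\tilde r$ in place of $r$, and for $\xi,\tilde\xi$ with $r=d_1=d_2=0$. Let
$$R=\sigma_1+c\kappa^2\alpha+c\kappa(|z|+\alpha^2)+\alpha|z|+\alpha^3+z^2 .$$
We apply \eqref{M31} to $M=\xi^2$, $\xi$, $\zeta^2-\xi^2$ and $\zeta-\xi$, in this order, and use \eqref{incid}. This gives
\begin{align}
p&\lle\sigma_2+c\kappa\alpha+|z|+\alpha^2,\label{e1}\\
b-a&\lle R,\label{e2}\\
d_2a+d_1z&\lle\sigma_2+c\kappa\alpha+c|z|+\alpha^2,\label{e3}\\
d_2z&\lle R+H\alpha+|r|\alpha^2 .\label{e4}
\end{align}
We will deduce
\begin{equation}\label{goal}
\alpha\lesssim\frac1{\kappa^2S},\qquad z,\,p\lesssim\frac1{\kappa S},\qquad b-a\lesssim\frac1S .
\end{equation}
If $|d_2|\asymp\kappa\asymp1$, then \eqref{e2}--\eqref{e4} give $\alpha+|z|\lle\sigma_2+c(\alpha+|z|)$, and \eqref{goal} follows.

\subsection{The degenerate case}
Now let $|d_1|\asymp1$. By \eqref{e3} and \eqref{e2},
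\begin{equation}\label{zbound}
z\lle\sigma_2+\kappa\alpha+\alpha^2,\qquad b-a\lle\sigma_2+c\alpha .
\end{equation}
As $\kappa^3S\geq1$, the first bound in \eqref{goal} implies the others, by \eqref{zbound}, \eqref{e1} and \eqref{e2}. To prove it we look at two more entries of $\Delta=\zeta-\xi$. The matrix $\tilde\Delta=\tilde\zeta-\tilde\xi$ equals $t^{-1}\Delta^*t$ for an upper triangular $t=1+O(c)$.

First, $\Delta^*_{22}=\Delta_{22}+a\Delta_{23}-b\Delta_{12}+O(\alpha^2)$ and $\Delta^*_{22}=\tilde\Delta_{22}+O(c\kappa)$. With \eqref{zeta} and \eqref{zbound} this gives $d_1a=\tilde r-r+O(c\kappa+c\alpha)$. By the choice of the intervals,
\begin{equation}\label{first}
\alpha\lle c(|r|+\kappa),\qquad\tilde r-r\lle\alpha+c\kappa .
\end{equation}

Secondly, for any bounded $M$,
$$M^*_{32}=M_{32}+a(M_{33}-M_{22})+O(|z|+\alpha^2),\qquad(t^{-1}M^*t)_{32}=\frac{t_{22}}{t_{33}}M^*_{32}+O(|M^*_{31}|).$$
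Taking $M=\xi$ shows $t_{22}/t_{33}=1+O(c\kappa+\alpha^2)$. Taking $M=\Delta$ then shows $\Delta^*_{32}=\tilde\Delta_{32}+O(H+\alpha^2)$. By \eqref{zeta} and \eqref{first} we have $\tilde\Delta_{32}-\Delta_{32}\lle H+\kappa\alpha$ and $\Delta_{33}-\Delta_{22}=3r+O(\kappa)$. Hence $r\alpha\lle H+\kappa\alpha+\alpha^2$. With \eqref{first} this gives
\begin{equation}\label{second}
r\alpha\lle H\qquad\text{if }|r|\geq c^{-1/3}\kappa .
\end{equation}

\emph{Case I:} $|r|w>c^{1/2}\kappa^2$. Then $|r|>c^{-1/2}\kappa$, and \eqref{second} gives $\alpha\lle w$. Moreover $w>\kappa^2$, and so $w\leq c^{-2}/(\kappa^2S)$ by \eqref{kappa}. This proves \eqref{goal}.

\emph{Case II:} $|r|w\leq c^{1/2}\kappa^2$. Then $H\ll c^{1/2}\kappa^2$, and \eqref{first} and \eqref{second} give $(|r|+\kappa)\alpha\lle c^{1/3}\kappa^2$. If $\kappa=\kappa_0$, then $\alpha\leq\kappa\lesssim1/(\kappa^2S)$ and we are done. Otherwise $|d_2|\asymp\kappa$, and \eqref{e2}--\eqref{e4} become
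$$b-a,\ d_2z\ \lle\ \sigma_1+c^{1/3}\kappa^2\alpha,\qquad d_2a+d_1z\lle\sigma_2+c^{1/3}\kappa\alpha .$$
Eliminating $z$ gives $\kappa^2\alpha\lle\sigma_1+c^{1/3}\kappa^2\alpha$. This proves \eqref{goal} in all cases.

\subsection{The volume}
By \eqref{goal}, the pair $(\bar n,p)$ lies in a set of measure $\lesssim\kappa^{-4}S^{-4}$. Fix it. Let $\mathcal V$ be the set of traceless $M$ with
$$M_{31}\lesssim\frac1S,\qquad M_{21},M_{32}\lesssim\frac1{wS},\qquad M_{22}\lesssim w,\qquad M_{11},M_{33}\lesssim\kappa,$$
and all other entries $\lesssim1$. Up to factors $T^{O(\delta)}$, this set is stable under conjugation by bounded upper triangular matrices. It is also stable under conjugation by $\bar n$, by \eqref{goal} and $\alpha\lesssim w\leq\kappa$.

Choose $\theta\in\cZ$ and $\theta'\in\cZ'$. Then $\cZ^+\subseteq\theta+\mathcal V$ and $\cZ'^+\subseteq\theta'+\mathcal V$. So \eqref{incid} confines each of $u_0\theta u_0^{-1}$ and $(u_0\tilde u)\theta'(u_0\tilde u)^{-1}$ to a fixed translate of $\mathcal V$. The $(3,2)$-, $(2,2)$- and $(1,1)$-entries of $u_0\theta u_0^{-1}$ have differentials $-dh$, $dn_{23}-dn_{12}$ and $dn_{12}$, up to $o(1)$, and the same is true for $\theta'$. Hence $u_0$ and $u_0\tilde u$ each lie in a set of measure
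$$\lesssim\frac1{wS}\cdot w\cdot\kappa=\frac\kappa S .$$
Altogether $\vol\mathcal A(u)\lesssim\kappa^{-4}S^{-4}(\kappa/S)^2$, which is \eqref{volume}. \hfill$\square$

\end{document}
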